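\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{observation}{Observation}

\newcommand{\dtsp}{\textsc{Deadline TSP}}
\newcommand{\tset}{\mathcal{T}}
\newcommand{\stock}{\mathcal{S}}
\newcommand{\ex}{\operatorname{ex}}

\title{Approximating Deadline TSP within a Constant Factor\\ in All Polynomially Bounded Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the problem of routing a vehicle through a metric space on $n$ nodes, each with a reward and a deadline, so as to maximize the reward of the nodes that are reached on time.

This problem is known as \dtsp{}. Bansal, Blum, Chawla, Meyerson (STOC 2004) gave a polynomial-time $O(\log n)$-approximation for it. Friggstad and Swamy (ICALP 2021) reached the factor $7.63+\varepsilon$ in time $n^{O(\log n\Delta)}$, where distances are integers of size at most $\Delta$. We give a randomized $(4+\varepsilon)$-approximation that runs in time polynomial in $n$ and $\Delta$. Thus \dtsp{} has a polynomial-time constant-factor approximation in every metric with polynomially bounded integer distances, and in particular in all unweighted graphs.

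We also extend the algorithm to distances given in binary. In time polynomial in the input length, it achieves a constant factor whenever $\Delta\le 2^{\operatorname{polylog} n}$, and the factor $O(\log n/\log\log n)$ on all instances. A constant factor for exponentially large distances remains open, but we obtain one if deadlines may be exceeded by a factor $1+2^{-\operatorname{polylog} n}$.
\end{abstract}

\section{Introduction}
\label{sec:introduction}
In many routing problems a vehicle cannot serve every customer, and has to decide both whom to visit and in which order. The basic example is \textsc{Orienteering}, which asks for a walk of bounded length that collects as much reward as possible. Blum et al.~\cite{BCKLMM} gave the first constant-factor approximation for it in general metrics, and the factor was later improved to $3$~\cite{BBCM} and to $2+\varepsilon$~\cite{CKP}. The length bound can be read as a deadline that all customers share. Giving each customer a deadline of its own leads to the following problem.

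\begin{definition}[\dtsp{}]
An instance consists of a metric space $(V,d)$ on $n$ nodes with integer distances, a root $r\in V$, deadlines $D\colon V\to\mathbb Z_{\ge0}$ and rewards $\pi\colon V\to\mathbb Q_{\ge0}$. A walk starts in $r$ at time $0$ and moves at unit speed. It \emph{collects} a node $v$ if it visits $v$ by time $D(v)$. The goal is to maximize the total reward of the collected nodes. We denote the optimum by $OPT$ and the diameter of the space by $\Delta$.
\end{definition}

Bansal et al.~\cite{BBCM} gave an $O(\log n)$-approximation for \dtsp{}. Whether a constant factor is possible in polynomial time is a long-standing question in vehicle routing. Chekuri and Kumar~\cite{CK} obtained one for a constant number of distinct deadlines. The recursive greedy algorithm of Chekuri and P\'al~\cite{CP} handles far more general rewards, but it loses a logarithmic factor and takes quasi-polynomial time. Friggstad and Swamy~\cite{FS} were the first to reach a constant for arbitrary deadlines and metrics, namely $7.63+\varepsilon$ in time $n^{O(\log n\Delta)}$. Ren and Salavatipour~\cite{RS} gave quasi-polynomial approximation schemes for doubling metrics and graphs of bounded treewidth, again with bounded distances. To our knowledge, no polynomial-time constant-factor approximation was known even for unweighted graphs.

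The exponent in the running time of Friggstad and Swamy has a clear source. They show that a good walk can be cut into $O(\log n\Delta)$ pieces, each of which is an \textsc{Orienteering} solution once its end points are known, and they enumerate all sequences of end points. One would like to choose the end points by dynamic programming instead. However, a node with a late deadline is available to many pieces. A dynamic program that adds up the rewards of the pieces may then prefer a walk that passes the same nodes $\Theta(\log n\Delta)$ times and counts them on every pass.

\subsection{Our contributions}
Our main result removes the enumeration, and it also lowers the constant. All algorithms in this paper are randomized. They always return a feasible solution, and they meet the stated factor with probability at least $1/2$, which can be amplified by repetition.

\begin{theorem}
\label{thm:main}
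For every fixed $\varepsilon>0$, \dtsp{} has a $(4+\varepsilon)$-approximation algorithm with running time polynomial in $n$ and $\Delta$.
\end{theorem}

This answers the question above for polynomially bounded distances. Our second result concerns distances given in binary, and it improves on the factor $O(\log n)$ for all instances.

\begin{theorem}
\label{thm:large}
\dtsp{} has a polynomial-time approximation algorithm with factor
\[
O\left(\frac{\min\{\log n,\ \log\log (n\Delta)\}}{\log\log n}\right).
\]
In particular, the factor is $O(c)$ if $\log\Delta\le(\log n)^c$ for some $c\ge1$.
\end{theorem}

We do not obtain a constant factor in polynomial time when $\Delta$ is exponentially large. In that case we only get one by relaxing the deadlines very slightly (Corollary~\ref{cor:soft}). We also derive a $(5+\varepsilon)$-approximation for a fleet of vehicles with depots (Corollary~\ref{cor:depots}).

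Our approach resembles the algorithm of Kaul, Luo, Mnich and R\"oglin~\cite{KLMR} for all-norm tree covers with depots. They sort the nodes into geometrically growing layers and decouple these by treating odd and even layers separately. They then work in doubling rounds. Each round computes a maximal matching and merges the leftover trees in pairs, and a round that fails to place all trees serves as evidence about every optimal solution. We use none of their theorems, and we proceed in three steps:
\begin{enumerate}
\item We cut an optimal walk into layers of geometrically growing excess and drop a periodic subfamily of them. This leaves $O(\log n\Delta)$ \emph{blocks}, each of which can be handled by \textsc{Orienteering}.
\item We join walks in pairs, in rounds that double the number of blocks. For every pair of end points, a round greedily packs walks whose collected sets are disjoint. If the packing becomes large, a random member hardly overlaps anything else, so double counting is harmless. If it gets stuck, the optimal walk must have a noticeable share of its reward among the packed nodes. Sampling one of them then \emph{reveals a node of the optimal walk} with probability far above $1/n$. In this way we handle $h$ blocks with an overhead of $2^{O(h\log^3h)}$ instead of $n^{O(h)}$, and add only $1+\varepsilon$ to the approximation factor.
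\item We apply the second step twice, with $h=O(\sqrt{\log n\Delta})$.
\end{enumerate}

The second step is the main new ingredient. The first is a variant of the decomposition of Friggstad and Swamy~\cite{FS}, which builds on the notion of excess from~\cite{BCKLMM}; a decomposition that loses only an $\varepsilon$-fraction of the reward appears in~\cite{RS}. Trying all middle nodes, and guessing rewards rather than times, are ideas of Chekuri and P\'al~\cite{CP}. The alternative between many disjoint sets and a small core is familiar from the sunflower lemma~\cite{ER} and from representative families~\cite{Monien}. The additive loss of $1$ is that of the greedy algorithm of Fisher, Nemhauser and Wolsey~\cite{FNW}. For Theorem~\ref{thm:large} we also use disjoint windows of deadlines, as Bansal et al.~\cite{BBCM} do.

\section{Preliminaries}
\label{sec:prel}
Logarithms are binary, and $w(S)=\sum_{v\in S}w(v)$ for node weights $w$, which are always non-negative. Walks may wait, since this never helps to meet a deadline.

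We fix an optimal solution and shortcut it to its collected nodes $o_1=r,o_2,\dots,o_{n'}$. It reaches $o_i$ at time $\tau_i=\sum_{j<i}d(o_j,o_{j+1})\le D(o_i)$. As $\tau_{n'}\le n\Delta$, we may assume that all deadlines are at most $n\Delta$. For $i\le j$, the \emph{excess} of the optimal walk between $o_i$ and $o_j$ is the integer
\[
\ex(i,j)=\tau_j-\tau_i-d(o_i,o_j).
\]
The triangle inequality gives the following.

\begin{observation}
\label{obs:excess}
For $i\le i'\le j'\le j$ we have $0\le\ex(i',j')\le\ex(i,j)$.
\end{observation}

Our algorithms work with a finite set $\tset$ of times. A \emph{state} is a pair $x=(v_x,T_x)\in V\times\tset$. A state $y$ \emph{follows} $x$ if $T_y\ge T_x+d(v_x,v_y)$; this relation is transitive. A set $A\subseteq V$ is \emph{collectable from $x$ to $y$} if some walk leaves $v_x$ at time $T_x$, reaches $v_y$ by time $T_y$, and visits every node of $A$ by its deadline. Such a set is always stored together with its walk.

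\begin{definition}[Routes and blocks]
A \emph{route} from $x$ to $y$ is a sequence $R$ of states $x=x_0,x_1,\dots,x_m,x_{m+1}=y$, written $x_i=(v_i,T_i)$, in which every state follows its predecessor and the inner nodes $v_1,\dots,v_m$ are distinct. Its weight is $w(R)=\sum_{i=1}^m w(v_i)$. An interval $B\subseteq\{1,\dots,m\}$ is a \emph{block} if
\begin{equation}
\label{eq:block}
T_j\le D(v_i)+d(v_i,v_j)\qquad\text{for all $i\le j$ in $B$.}
\end{equation}
We call $R$ a \emph{$k$-route} if $\{1,\dots,m\}$ can be partitioned into at most $k$ blocks.
\end{definition}

Taking $i=j$ in~\eqref{eq:block} shows that a $k$-route visits all its inner nodes on time.

\begin{definition}[Solver]
A \emph{$(\beta,k)$-solver} receives node weights $w$ and states $x,y$ such that $y$ follows $x$. It returns a set $A$ that is collectable from $x$ to $y$. With probability at least $1/2$, we have $w(A)\ge w(R)/\beta$ for every $k$-route $R$ from $x$ to $y$.
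\end{definition}

We need only one result from the literature. It is usually stated for unit weights, and it extends to general weights by the standard scaling argument.

\begin{lemma}[Chekuri, Korula and P\'al~\cite{CKP}]
\label{lem:orienteering}
For every fixed $\varepsilon>0$ there is a polynomial-time algorithm for the following task. Given a metric with node weights, nodes $s,t$ and a bound $\Lambda\ge d(s,t)$, it finds an $s$-$t$ walk of length at most $\Lambda$ whose node set has at least a $1/(2+\varepsilon)$ fraction of the largest possible weight.
\end{lemma}

\begin{lemma}
\label{lem:base}
For every fixed $\varepsilon>0$ there is a $(2+\varepsilon,1)$-solver whose running time is polynomial in the input length and $|\tset|$.
\end{lemma}
\begin{proof}
We try every state $z$ such that $z$ follows $x$ and $y$ follows $z$. Let $U_z=\{v\mid T_z\le D(v)+d(v,v_z)\}$. We apply Lemma~\ref{lem:orienteering} to $v_x$, $v_z$ and the bound $T_z-T_x$, with all weights outside $U_z$ set to zero. If the resulting walk starts at time $T_x$ and visits $v\in U_z$, it does so by time $T_z-d(v,v_z)\le D(v)$. Its nodes in $U_z$ are therefore collectable from $x$ to $y$, and we return the heaviest set found.

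Now let $R$ be a $1$-route with $m\ge1$ inner nodes and take $z=x_m$. By~\eqref{eq:block} all inner nodes lie in $U_z$, and the walk $v_0,\dots,v_m$ respects the length bound.
\end{proof}

\section{A Constant-Factor Approximation for Deadline TSP}
\label{sec:main}
We first show that a logarithmic number of blocks is enough. The time saved by skipping some parts of the optimal walk pays for reordering the later parts.

\begin{lemma}
\label{lem:layers}
Let $p\ge2$ be an integer and $\tset=\{0,1,\dots,(n+1)\Delta\}$. There is an $O(p\log n\Delta)$-route $R$ from $(r,0)$ to $(r,(n+1)\Delta)$ with $\pi(R)\ge(1-1/p)\,OPT$.
\end{lemma}
\begin{proof}
We partition $\{1,\dots,n'\}$ into layers $L_j=\{a_j,\dots,a_{j+1}-1\}$, starting with $a_1=1$. Suppose that $a_j$ and the numbers $e_1,\dots,e_{j-1}$ are defined, and set
\[
c_j=\min_{0\le z<p}\ \sum_{l<j,\ l\equiv z \bmod p}e_l .
\]
Let $a_{j+1}$ be the least index with $\ex(a_j,a_{j+1})>c_j$, and let $e_j=\ex(a_j,a_{j+1})$. If there is no such index, then $L_j$ takes all remaining indices and is the last layer.

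The $c_j$ are non-decreasing and $e_j\ge c_j+1$. Every residue class contains one of $j,\dots,j+p-1$, so $c_{j+p}\ge2c_j+1$ whenever layer $j+p$ exists. Since $c_j\le\tau_{n'}\le n\Delta$, there are $O(p\log n\Delta)$ layers.

We delete the layers of the residue class $z$ with the least reward and visit the other nodes in their old order. For a deleted layer $L_l$ other than the last, going directly from $o_{a_l}$ to $o_{a_{l+1}}$ saves time $e_l$. Omitting $o_{a_l}$ as well can only save more. A remaining node $o_i$ with $i\in L_j$ is thus reached at an integer time $T_i\le\tau_i-c_j$. For $i\le i'$ in $L_j$, Observation~\ref{obs:excess} gives $\ex(i,i')\le c_j$, and so
\[
T_{i'}\le\tau_i+d(o_i,o_{i'})+\ex(i,i')-c_j\le D(o_i)+d(o_i,o_{i'}).
\]
Hence every remaining layer is a block. All its times are at most $n\Delta$, so the route can end in $(r,(n+1)\Delta)$.
\end{proof}

The next lemma is the core of the paper. It holds for every finite set $\tset$.

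\begin{lemma}
\label{lem:boost}
Fix $\beta\ge1$ and $\varepsilon\in(0,1]$, and let $h\ge2$. Given a $(\beta,k)$-solver, one can construct a $(\beta+1+\varepsilon,hk)$-solver. Its number of calls to the given solver and its remaining running time are at most $2^{O(h\log^3h)}$ times a polynomial in the input length and $|\tset|$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R$ be the $K$-route from Lemma~\ref{lem:layers}, where $K=O(p\log n\Delta)$, and let $h=\max\{2,\lceil\sqrt K\rceil\}$. We start from Lemma~\ref{lem:base} and apply Lemma~\ref{lem:boost} twice, each time with accuracy $1/p$. This yields a $(4+3/p,h^2)$-solver, which we run from $(r,0)$ to $(r,(n+1)\Delta)$ with weights $\pi$. The approximation factor is $(4+3/p)/(1-1/p)$, which is at most $4+\varepsilon$ for a large enough constant $p$. The running time is polynomial in $n$ and $\Delta$, because $|\tset|=O(n\Delta)$ and $2^{O(h\log^3h)}=(n\Delta)^{o(1)}$.
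\end{proof}

It remains to prove Lemma~\ref{lem:boost}.

\subsection{Packing walks in doubling rounds}
\label{ssec:algorithm}
Let $R=(x_0,\dots,x_{m+1})$, with $x_j=(v_j,T_j)$, be a heaviest $hk$-route between the two input states. We may assume $w(R)>0$. We may also assume that we know a number $W$ with $w(R)\le W\le2w(R)$, since we can try all positive values $2^sw(v)$ with $v\in V$ and $0\le s\le\lceil\log n\rceil$ and keep the best result. No inner node of $R$ is heavier than $W$, so we reset all larger weights to zero. We use the parameters
\[
\ell=\lceil\log h\rceil,\quad
\delta=\frac1{\lceil2(\beta+5)^2h\ell/\varepsilon\rceil},\quad
g=\delta W,\quad
\gamma=\frac{\delta g}{6(\beta+1)},\quad
N_i=\Bigl(\frac{31}{\delta}\Bigr)^{\ell+1-i}.
\]
Here $g$ is an amount of weight that we can afford to neglect. Let $Q$ be the set of multiples of $\gamma$ in $[0,W]$; its elements are called \emph{quotas}. To \emph{trim} a set of weight at least $q\in Q$ means to replace it by an inclusion-minimal subset of weight at least $q$. A trimmed set weighs at most $2W$. Finally, let
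\[
\rho=\Bigl(\frac{\delta}{12|Q|N_0}\Bigr)^{10/\delta}
\qquad\text{and}\qquad
M=\Bigl\lceil\rho^{-1}\ln\bigl(2\ell(n+2)^2|\tset|N_0\bigr)\Bigr\rceil .
\]

The algorithm runs in rounds $i=1,\dots,\ell$. Round $i$ builds a \emph{stock} $\stock_i(x,t,q)$ for every state $x$, node $t$ and quota $q$. This is a list of at most $N_i$ members $(S,y)$, where $y$ is a state at $t$, the set $S$ is collectable from $x$ to $y$, and $q\le w(S)\le2W$. We call $T_y$ the \emph{end time} of the member. The sets in one stock are pairwise disjoint, and their union is the \emph{pool} of the stock. A stock with $N_i$ members is \emph{full}. All stocks $\stock_0(x,t,q)$ are empty.

To build $\stock_i(x,t,q)$, we start with the empty list and repeat the following $N_i$ times.
\begin{enumerate}
\item Let $F$ be the current pool. For every node $u$, run $M$ independent \emph{trials} with middle node $u$, as described below. A trial is either void, or it returns a state $y$ at $t$ and a set $A\subseteq V\setminus F$ that is collectable from $x$ to $y$.
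\item If no trial returns a set of weight at least $q$, stop. Otherwise take such a trial with the smallest $T_y$, trim its set, and append the result to the stock.
\end{enumerate}

A trial maintains a state $z$, a set $A$, and a list of nodes that it still has to visit. Initially $z=x$, $A=\emptyset$, and the list is $(u,t)$. We write $G=F\cup A$ for the nodes that are used up. While the list is non-empty, let $v$ be its first entry. The trial picks a quota $q'\in Q$ and one of the following three moves, both uniformly at random.
\begin{description}
\item[Solve.] For every state $(v,T)$ that follows $z$, call the given solver from $z$ to $(v,T)$ with the weights on $G$ set to zero. Among the returned sets $S$ with $w(S\setminus G)\ge q'$, take the one with the smallest $T$. Trim $S\setminus G$ to the quota $q'$, add it to $A$, and set $z=(v,T)$.
\item[Draw.] Pick a uniformly random member $(S,y)$ of $\stock_{i-1}(z,v,q')$. Add $S\setminus G$ to $A$, and set $z=y$.
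\item[Split.] Pick a node from the pool of $\stock_{i-1}(z,v,q')$ with probability proportional to its weight, and put it at the front of the list.
\end{description}
After a Solve or Draw move, the first entry $v$ is removed from the list. If the list is still non-empty, $v\notin G$ and $T_z\le D(v)$, then $v$ is also added to $A$. The trial returns $z$ and $A$ once the list is empty. It is void if a chosen move cannot be carried out, or if the list is not empty after $10/\delta$ moves.

After round $\ell$, we consider all members of the stocks $\stock_\ell(x_0,v_{m+1},q)$, $q\in Q$, whose end time is at most $T_{m+1}$. We also call the given solver once from $x_0$ to $x_{m+1}$. The output is the heaviest of all these sets.

A trial only concatenates walks, so the output is always collectable. For fixed $\beta$ and $\varepsilon$ we have $1/\delta=O(h\log h)$, $|Q|=O(1/\delta^2)$ and $\log N_0=O(\log^2h)$. Hence $1/\rho=2^{O(h\log^3h)}$, which gives the running time claimed in Lemma~\ref{lem:boost}.

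\subsection{Comparing the stocks with the best route}
\label{ssec:analysis}
We partition $\{1,\dots,m\}$ into at most $h$ intervals of at most $k$ blocks each. An index $j$ is a \emph{cut} if $j$ and $j+1$ lie in different intervals. For $0\le a<b\le m+1$, let
\[
R(a,b)=\{v_{a+1},\dots,v_{b-1}\},
\]
and let $\kappa(a,b)$ be the number of cuts $j$ with $a<j<b-1$. Then $\kappa(0,m+1)<h\le2^\ell$. If $\kappa(a,b)=0$, then $R(a,b)$ is covered by at most $k$ blocks.

We call $(a,b)$ an \emph{$i$-pair} if $1\le\kappa(a,b)<2^i$. For an $i$-pair, the median $c$ of the cuts counted by $\kappa(a,b)$ satisfies $\kappa(a,c),\kappa(c,b)<2^{i-1}$. We call $v_c$ the \emph{midpoint} of the pair. The weight that round $i$ should obtain between $v_a$ and $v_b$ is
\[
f_i(a,b)=\frac{w(R(a,b))-(\beta+4)\,i\,\kappa(a,b)\,g}{\beta+1}.
\]
Let $q_i(a,b)$ be the largest quota that is at most $\max\{0,f_i(a,b)\}$, so that $q_i(a,b)\ge f_i(a,b)-\gamma$.

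\begin{definition}[Sound round]
\label{def:sound}
Round $i$ is \emph{sound} if for every $i$-pair $(a,b)$ and every $T\in\tset$ with $T\le T_a$, the stock $\stock_i((v_a,T),v_b,q_i(a,b))$ has at least one of the following properties:
\begin{enumerate}
\item[(S1)] it is full, and all its end times are at most $T_b$;
\item[(S2)] its pool $F$ satisfies $w(F\cap R(a,b))>g$.
\end{enumerate}
\end{definition}

There are no $0$-pairs, so round $0$ is sound. The next lemma shows that a trial can profit from either property.

\begin{lemma}
\label{lem:trial}
Suppose that round $i-1$ is sound. Let $(a,b)$ be an $i$-pair and let $T\le T_a$. Consider a trial of round $i$ from $(v_a,T)$ to $v_b$ whose middle node is the midpoint of $(a,b)$, and suppose that $w(F\cap R(a,b))\le g$. With probability at least $\rho$, the trial ends by time $T_b$ and returns a set $A$ with $w(A)\ge f_i(a,b)$.
\end{lemma}
\begin{proof}
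We define which outcomes of a move are \emph{lucky}, and follow a trial in which all moves are lucky. Such a trial keeps the following invariant. The state $z$ is at a node $v_{a'}$ and has $T_z\le T_{a'}$. The list consists of nodes of $R$ with increasing indices larger than $a'$, the last of which is $b$. Any two consecutive indices among these, starting with $a'$, have $\kappa<2^{i-1}$. This holds initially by the choice of the midpoint.

Let $v_{b'}$ be the first entry of the list. We distinguish three cases.

\medskip\noindent
\emph{Case 1: $\kappa(a',b')=0$.} Then $z,x_{a'+1},\dots,x_{b'}$ is a $k$-route. The move is lucky if it is Solve, $q'$ is the largest quota that is at most $w(R(a',b')\setminus G)/\beta$, and the call for the state $x_{b'}$ reaches weight $q'$. Given the first two conditions, the third holds with probability at least $1/2$. The move then ends by time $T_{b'}$, and the set $A'$ that it adds satisfies
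\begin{equation}
\label{eq:solve}
\beta\,w(A')\ge w(R(a',b')\setminus G)-\beta\gamma .
\end{equation}

In the other two cases $(a',b')$ is an $(i-1)$-pair. A lucky move must then pick $q'=q_{i-1}(a',b')$. By soundness, the stock $\stock=\stock_{i-1}(z,v_{b'},q')$ satisfies (S1) or (S2).

\medskip\noindent
\emph{Case 2: $\stock$ satisfies (S1).} The move is lucky if it is Draw and the chosen set meets $G\cup R(a,b)$ in weight at most $g$. We have $w(F)\le2N_iW$, and each of the at most $10/\delta$ moves adds at most $3W$ to $w(A)$. Therefore
\[
w(G\cup R(a,b))\le(2N_i+30/\delta+1)\,W\le3N_iW .
\]
The sets of $\stock$ are disjoint, so at most $3N_i/\delta\le N_{i-1}/2$ of them meet $G\cup R(a,b)$ in weight more than $g$. As $\stock$ is full, the chosen set is suitable with probability at least $1/2$. The move then ends by time $T_{b'}$. The set $A'$ that it adds has weight at least $f_{i-1}(a',b')-\gamma-g$, so
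\begin{equation}
\label{eq:draw}
\begin{aligned}
(\beta+1)\,w(A')&\ge w(R(a',b'))-(\beta+4)(i-1)\kappa(a',b')g-(\beta+1)(\gamma+g),\\
w(A'\cap R(a,b))&\le g .
\end{aligned}
\end{equation}

\medskip\noindent
\emph{Case 3: $\stock$ satisfies (S2) but not (S1).} Let $X$ be the intersection of its pool with $R(a',b')$, so $w(X)>g$. Call $v_j\in X$ \emph{central} if the nodes of $X$ before $v_j$ weigh at most $\frac34w(X)$, and so do those after $v_j$. The nodes that violate the first condition weigh at most $\frac14w(X)$ in total, and likewise for the second. Hence the central nodes weigh at least $g/2$. The move is lucky if it is Split and picks a central node $v_j$. The pool weighs at most $2N_0W$, so the sampled node is central with probability at least $\delta/(4N_0)$. Each of $R(a',j)$ and $R(j,b')$ then misses at least a quarter of the weight of $X$, which gives
\begin{equation}
\label{eq:split}
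\max\{w(R(a',j)),\,w(R(j,b'))\}\le w(R(a',b'))-g/4 .
\end{equation}

\medskip
In all three cases a lucky move preserves the invariant. Given that all earlier moves were lucky, the next one is lucky with probability at least $\delta/(12|Q|N_0)$.

We next count the moves. We claim that a pair $(a',b')$ with $w(R(a',b'))=\omega$ causes at most $\max\{0,4\omega/g-1\}$ Split moves, including those inside its parts. We use induction on $b'-a'$. If the pair is split, then $\omega>g$, and its two parts have weights $\omega_1+\omega_2\le\omega$.
\begin{itemize}
\item If both parts are split again, the count is at most $1+(4\omega_1/g-1)+(4\omega_2/g-1)$.
\item If exactly one is, the count is at most $1+4(\omega-g/4)/g-1$ by~\eqref{eq:split}.
\item If neither is, the count is $1$.
\end{itemize}
Each of these is at most $4\omega/g-1$, which proves the claim. So a lucky trial makes at most $4W/g=4/\delta$ Split moves, and at most $4/\delta+2\le6/\delta$ other moves. It is therefore not void, it ends by time $T_b$, and it occurs with probability at least $\rho$.

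It remains to bound $w(A)$. Write $\kappa=\kappa(a,b)\ge1$. The pairs handled by Draw moves have disjoint interiors, so their $\kappa$-values sum to at most $\kappa$. Each of these values is positive, so there are at most $\kappa$ Draw moves. Let $A_2$ be the union of the sets $A'$ from Case~2, and let $A_1=A\setminus A_2$. Let $Y$ be $R(a,b)$ without the sets $R(a',b')$ from Case~2.

The set $Y$ consists of the sets $R(a',b')$ from Case~1 and of the list entries other than the last. Such an entry $v_j$ is reached by time $T_j\le D(v_j)$, so it is added to $A_1$ unless it already lies in $G$. At all times $G\subseteq F\cup A_1\cup A_2$. If there are $s_1$ Solve moves, then~\eqref{eq:solve} and the second line of~\eqref{eq:draw} yield
\[
\beta\,w(A_1)\ge w\bigl(Y\setminus(F\cup A_1\cup A_2)\bigr)-\beta\gamma s_1\ge w(Y)-g-w(A_1)-\kappa g-\beta\gamma s_1 .
\]
If there are $s_2\le\kappa$ Draw moves, the first line of~\eqref{eq:draw} yields
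\[
(\beta+1)\,w(A_2)\ge w(R(a,b)\setminus Y)-(\beta+4)(i-1)\kappa g-(\beta+1)\kappa g-(\beta+1)\gamma s_2 .
\]
We add the two inequalities and use $(\beta+1)\gamma(s_1+s_2)\le g$ to obtain
\begin{align*}
(\beta+1)\,w(A)&\ge w(R(a,b))-(\beta+4)(i-1)\kappa g-(\beta+2)\kappa g-2g\\
&\ge w(R(a,b))-(\beta+4)\,i\,\kappa g . \qedhere
\end{align*}
\end{proof}

Note that the factor $\beta+1$ does not grow from round to round. A set found by Solve may use up nodes of $R$ that a later move needs, and this costs the additive $1$. A set taken from a full stock is almost disjoint from $R$, so that cost is not paid again.

\begin{proof}[Proof of Lemma~\ref{lem:boost}]
If $\kappa(0,m+1)=0$, then $R$ is a $k$-route and the final call to the given solver suffices. So assume that $(0,m+1)$ is an $\ell$-pair.

Consider a round $i$, an $i$-pair $(a,b)$, a time $T\le T_a$, and one repetition in the construction of $\stock_i((v_a,T),v_b,q_i(a,b))$. We say that the repetition \emph{fails} if round $i-1$ is sound and the current pool meets $R(a,b)$ in weight at most $g$, but no member with end time at most $T_b$ is appended. By Lemma~\ref{lem:trial}, this has probability at most $(1-\rho)^M\le e^{-\rho M}$. There are at most $\ell(n+2)^2|\tset|N_0$ such events. By the choice of $M$, none of them occurs with probability at least $1/2$.

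In that case all rounds are sound, by induction on $i$. Indeed, if a stock from Definition~\ref{def:sound} violates (S2), then its pool met $R(a,b)$ in weight at most $g$ throughout its construction. Every repetition then appended a member with end time at most $T_b$, which is (S1).

The pool is empty in the first repetition. Hence the first member of $\stock_\ell(x_0,v_{m+1},q_\ell(0,m+1))$ exists and has end time at most $T_{m+1}$. Since $g\le2\delta\,w(R)$, its weight is at least
\[
f_\ell(0,m+1)-\gamma\ge\frac{w(R)-(\beta+5)\ell hg}{\beta+1}\ge\Bigl(1-\frac{\varepsilon}{\beta+5}\Bigr)\frac{w(R)}{\beta+1}\ge\frac{w(R)}{\beta+1+\varepsilon}. \qedhere
\]
\end{proof}

\section{Deadline TSP with Large Distances}
\label{sec:large}
Two things go wrong when distances are given in binary. There are too many integer times to list, and there may be too many blocks for a constant number of applications of Lemma~\ref{lem:boost}. The first problem is solved by the following variant of Lemma~\ref{lem:layers}, which we prove in Appendix~\ref{apx:times}.

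\begin{lemma}
\label{lem:times}
One can compute in polynomial time a set $\tset$ of $O(n^4\log n\Delta)$ times for which there is a $K$-route $R$ from $(r,0)$ to $(r,(n+1)\Delta)$ with $K=O(\min\{n,\log n\Delta\})$ and $\pi(R)\ge OPT/2$.
\end{lemma}

For the second problem we use that walks cannot count the same node twice if they count nodes from disjoint windows of deadlines. The algorithm is as follows.
\begin{enumerate}
\item Take $\tset$ from Lemma~\ref{lem:times} and let $h=\max\{2,\lceil\sqrt{\log n}\rceil\}$. Lemmas~\ref{lem:base} and~\ref{lem:boost} give a $(4,h)$-solver that runs in polynomial time.
\item Build an acyclic digraph on the states, with an arc $(x,y)$ whenever $y$ follows $x$ and $T_x<T_y$.
\item For every arc $(x,y)$, run the solver $\lceil\log 2n\rceil$ times, with weight $\pi(v)$ on the nodes with $T_x\le D(v)<T_y$ and weight zero elsewhere. The weight of the arc is the best result.
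\item Find a heaviest path that starts in $(r,0)$, and concatenate the walks of its arcs.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
The windows $[T_x,T_y)$ along a path are disjoint, so the output collects at least the weight of the path. It remains to exhibit a heavy path.

Let $B_1,\dots,B_K$ be the blocks of the route $R$ from Lemma~\ref{lem:times}, all non-empty. Let $y_j$ be the last state of $B_j$. Put $y_0=(r,0)$, and $y_j=(r,(n+1)\Delta)$ for $j>K$. Let $E_j$ be the time of $y_j$. A node $v$ of $B_j$ is visited on time, so $D(v)\ge E_{j-1}$. Let $s(v)$ be the least $s\ge0$ with $D(v)<E_{j+s}$. Since $D(v)\le n\Delta$, we have $s(v)\le K$. We assign $v$ to class $0$ if $s(v)<h$, and to class $i\ge1$ if $h^i\le s(v)<h^{i+1}$. There are at most $1+\log_hK$ classes.

Fix the class $i$ with the largest reward. We divide the sequence of blocks into \emph{bundles} of $h^i$ consecutive blocks, and into \emph{groups} of $H=h^{i+1}$ consecutive blocks. Group $l\ge0$ consists of the blocks $B_j$ with $lH<j\le(l+1)H$, so it has at most $h$ bundles.

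After all other nodes are omitted, the class-$i$ nodes of one bundle satisfy~\eqref{eq:block}. For $i=0$ this holds because the bundle is a block. For $i\ge1$, a class-$i$ node $v$ of $B_j$ has $D(v)\ge E_{j+h^i-1}$, which is at least every time in its bundle. The class-$i$ nodes of group $l$ therefore form an $h$-route from $y_{lH}$ to $y_{(l+2)H}$. Each of them, say $v$ in $B_j$, satisfies
\[
E_{lH}\le E_{j-1}\le D(v)<E_{j+s(v)}\le E_{(l+2)H}.
\]
So if group $l$ contains such nodes, then $(y_{lH},y_{(l+2)H})$ is an arc. Its weight is at least a quarter of their reward, except with probability $1/(2n)$. With probability at least $1/2$ this holds for all groups.

Distinct states among the $y_j$ have distinct times, because $d$ is a metric. After repeated states are removed, the sequences $y_0,y_{2H},y_{4H},\dots$ and $y_0,y_H,y_{3H},\dots$ are thus paths in the digraph. Together they contain the arcs of all groups, so one of them has weight at least
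\[
\frac{\pi(R)}{8(1+\log_hK)}\ge\frac{OPT}{16(1+\log_hK)}.
\]
The theorem follows from $\log h=\Theta(\log\log n)$ and the bound on $K$.
\end{proof}

\section{Depots and Soft Deadlines}
\label{sec:consequences}
We record two consequences, both obtained by standard reductions. In the first, there is one vehicle at each of several depots, and a node is collected if some vehicle reaches it on time.

\begin{corollary}
\label{cor:depots}
For every fixed $\varepsilon>0$, \dtsp{} with any number of depots has a $(5+\varepsilon)$-approximation algorithm with running time polynomial in the input length and $\Delta$.
\end{corollary}
\begin{proof}
We run the algorithm of Theorem~\ref{thm:main} for one depot after the other, with reward zero on the nodes collected so far. By repetition, all runs succeed with probability at least $1/2$. Let $A_j$ be the set newly collected by vehicle $j$, and let $A=\bigcup_jA_j$. Partition the nodes of an optimal solution into sets $O_j$ collected by the individual vehicles. Then $(4+\varepsilon)\pi(A_j)\ge\pi(O_j\setminus A)$, and summing over $j$ gives $(4+\varepsilon)\pi(A)\ge OPT-\pi(A)$.
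\end{proof}

Bansal et al.~\cite{BBCM} achieve the factor $O(\log(1/\varepsilon))$ if deadlines may be exceeded by a factor $1+\varepsilon$. The following bound stays constant down to $\varepsilon=2^{-\operatorname{polylog} n}$, for arbitrary $\Delta$.

\begin{corollary}
\label{cor:soft}
Let $\varepsilon\in(0,1]$. In time polynomial in the input length and $\log(1/\varepsilon)$, one can find a walk such that the nodes $v$ it visits by time $(1+\varepsilon)D(v)$ have reward at least $OPT/O\bigl(\log\log(n/\varepsilon)/\log\log n\bigr)$.
\end{corollary}
\begin{proof}
The root is collected at time $0$, and nodes with $d(r,v)>D(v)$ can be discarded. Let $Z=\lceil8/\varepsilon\rceil$, and let $V_j$ be the set of remaining nodes with $Z^j\le D(v)<Z^{j+1}$. For each non-empty $V_j$, put $\eta=\varepsilon Z^j/(4n)$ and consider the instance on $V_j\cup\{r\}$ with distances $\lceil d/\eta\rceil$ and deadlines $\lfloor D/\eta\rfloor+n$. This is a metric of diameter $O(n/\varepsilon^2)$. The optimal walk, shortcut to $V_j$, has at most $n$ edges and so meets the new deadlines. We apply the algorithm of Section~\ref{sec:large} to each of these instances, with $h$ chosen for the original $n$.

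In the original metric, the walk found for $V_j$ reaches each of its collected nodes $v$ by time $D(v)+\varepsilon Z^j/4$. It can be back at $r$ by time $3Z^{j+1}$. We keep the even or the odd indices $j$, whichever gives more reward, and run their walks in increasing order. The walk for $V_j$ is then delayed by at most $4Z^{j-1}\le\varepsilon Z^j/2$, so $v$ is reached by time $(1+\varepsilon)D(v)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBCM} N.~Bansal, A.~Blum, S.~Chawla, and A.~Meyerson. Approximation algorithms for deadline-TSP and vehicle routing with time-windows. In \emph{Proc. STOC}, 2004.
\bibitem{BCKLMM} A.~Blum, S.~Chawla, D.~R. Karger, T.~Lane, A.~Meyerson, and M.~Minkoff. Approximation algorithms for orienteering and discounted-reward TSP. \emph{SIAM J. Comput.}, 37(2), 2007.
\bibitem{CKP} C.~Chekuri, N.~Korula, and M.~P\'al. Improved algorithms for orienteering and related problems. \emph{ACM Trans. Algorithms}, 8(3), 2012.
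\bibitem{CK} C.~Chekuri and A.~Kumar. Maximum coverage problem with group budget constraints and applications. In \emph{Proc. APPROX}, 2004.
\bibitem{CP} C.~Chekuri and M.~P\'al. A recursive greedy algorithm for walks in directed graphs. In \emph{Proc. FOCS}, 2005.
\bibitem{ER} P.~Erd\H{o}s and R.~Rado. Intersection theorems for systems of sets. \emph{J. London Math. Soc.}, 35, 1960.
\bibitem{FNW} M.~L. Fisher, G.~L. Nemhauser, and L.~A. Wolsey. An analysis of approximations for maximizing submodular set functions II. \emph{Math. Programming Study}, 8, 1978.
\bibitem{FS} Z.~Friggstad and C.~Swamy. Constant-factor approximation to deadline TSP and related problems in (almost) quasi-polytime. In \emph{Proc. ICALP}, 2021.
\bibitem{KLMR} M.~Kaul, K.~Luo, M.~Mnich, and H.~R\"oglin. Approximate minimum tree cover in all symmetric monotone norms simultaneously. arXiv:2501.05048, 2025.
\bibitem{Monien} B.~Monien. How to find long paths efficiently. \emph{Ann. Discrete Math.}, 25, 1985.
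\bibitem{RS} K.~Ren and M.~R. Salavatipour. Approximation schemes for orienteering and deadline TSP in doubling metrics. In \emph{Proc. ICALP}, 2025.
\end{thebibliography}

\appendix

\section{Restricting to Polynomially Many Times}
\label{apx:times}
We prove Lemma~\ref{lem:times}. The \emph{slack} of $o_i$ is $\sigma_i=D(o_i)-\tau_i\ge0$. We let a layer continue for as long as its nodes have enough slack. Each layer then has a nearly tight deadline inside it or just after it, and that deadline determines all times in the layer up to the precision we need.

Let $\tset$ consist of $0$, of $(n+1)\Delta$, and of all numbers in $[0,n\Delta]$ of the form
\[
D(u)-d(a,u)+d(a,v)+z\cdot\frac{2^s}{16n},
\]
where $u,a,v\in V$, and $z,s$ are integers with $|z|\le96n$ and $0\le s\le\log(2n\Delta)$. This set has the claimed size.

\paragraph{Layers.}
We define layers $L_j=\{a_j,\dots,b_j\}$ for $j=1,\dots,J$, starting with $a_1=1$. Given $a_j$ and $e_1,\dots,e_{j-1}$, let $c_j=e_{j-1}+e_{j-3}+\cdots$, where $c_1=0$. Let $b_j$ be the largest index $b\ge a_j$ with
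\[
2\ex(a_j,b)\le c_j+\min_{a_j\le i\le b}\sigma_i .
\]
The index $b=a_j$ satisfies this condition. Put $\mu_j=c_j+\min_{i\in L_j}\sigma_i$. If $b_j=n'$, we stop and set $J=j$. Otherwise we set $a_{j+1}=b_j+1$ and $e_j=\ex(a_j,a_{j+1})$. The maximality of $b_j$ gives
\begin{equation}
\label{eq:growth}
2e_j>\min\{\mu_j,\ c_j+\sigma_{a_{j+1}}\}\ge c_j .
\end{equation}

For $j<J$, let $S_j=e_1+\dots+e_j=c_j+c_{j+1}$. Then $1\le S_j\le n\Delta$. For $j+2<J$, \eqref{eq:growth} implies $S_{j+2}-S_j\ge(c_{j+1}+c_{j+2})/2=S_{j+1}/2\ge S_j/2$. Hence $J=O(\log n\Delta)$, and clearly $J\le n$.

\paragraph{Anchors.}
Let $\lambda_j=\min\{\mu_j,2e_j\}$ for $j<J$, and let $\lambda_J=\mu_J$. These are integers with $c_j\le\lambda_j\le2n\Delta$. By Observation~\ref{obs:excess}, $\ex(i,i')\le\lambda_j/2$ for all $i\le i'$ in $L_j$.

We claim that some index $u\ge a_j$ satisfies $\sigma_u+\ex(a_j,u)\le\frac32\lambda_j$. If $\lambda_j=\mu_j$, we take an index of minimum slack in $L_j$. Otherwise $\lambda_j=2e_j<\mu_j$. Then~\eqref{eq:growth} gives $\sigma_{a_{j+1}}<\lambda_j$, and we take $u=a_{j+1}$. For $i\in L_j$ define
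\[
\theta_i=D(o_u)-d(o_{a_j},o_u)+d(o_{a_j},o_i)=\tau_i+\sigma_u+\ex(a_j,u)-\ex(a_j,i).
\]
Then $|\theta_i-\tau_i|\le\frac32\lambda_j$.

\paragraph{Rounded times.}
If $\lambda_j=0$, we set $T_i=\tau_i=\theta_i$ for $i\in L_j$. Otherwise let $\eta=2^{\lfloor\log\lambda_j\rfloor}/(16n)$, so that $\lambda_j/32<n\eta\le\lambda_j/16$. For $i\in L_j$, let $T_i$ be the least element of $\theta_i+\eta\mathbb Z$ that is at least $\tau_i-\frac34c_j+(i-a_j)\eta$. In both cases,
\begin{equation}
\label{eq:rounded}
\tau_i-\tfrac34c_j\le T_i\le\tau_i-\tfrac34c_j+\tfrac1{16}\lambda_j ,
\end{equation}
and $T_{i+1}-T_i\ge\tau_{i+1}-\tau_i=d(o_i,o_{i+1})$ whenever $i,i+1\in L_j$.

For $i\le i'$ in $L_j$, we have $\ex(i,i')+\frac1{16}\lambda_j\le\frac9{16}\mu_j\le\frac9{16}(c_j+\sigma_i)$. Together with~\eqref{eq:rounded} this gives
\[
T_{i'}\le\tau_i+d(o_i,o_{i'})+\tfrac9{16}(c_j+\sigma_i)-\tfrac34c_j\le D(o_i)+d(o_i,o_{i'}).
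\]
So each layer satisfies~\eqref{eq:block}, and in particular $T_i\le n\Delta$. Also $T_i\ge0$, because $c_j\le\tau_{a_j}$. Finally $|T_i-\theta_i|\le3\lambda_j$, which is less than $96n\eta$ when $\lambda_j>0$. Hence $T_i\in\tset$.

\paragraph{The route.}
We keep the odd or the even layers, whichever have more reward, and visit their nodes at the times $T_i$. It remains to check that each kept layer can be reached in time.

The first kept layer has $j\in\{1,2\}$. In both cases $\tau_{a_j}-c_j=d(r,o_{a_j})$, so its first state follows $(r,0)$ by~\eqref{eq:rounded}.

Now consider two kept layers $L_j$ and $L_{j+2}$. We have $c_{j+2}=c_j+e_{j+1}$ and $\ex(b_j,a_{j+2})\ge e_{j+1}$. Moreover, \eqref{eq:growth} gives $e_{j+1}\ge c_{j+1}/2\ge e_j/2\ge\lambda_j/4$. By~\eqref{eq:rounded},
\begin{align*}
T_{a_{j+2}}-T_{b_j}&\ge\tau_{a_{j+2}}-\tau_{b_j}-\tfrac34e_{j+1}-\tfrac1{16}\lambda_j\\
&\ge d(o_{b_j},o_{a_{j+2}})+\tfrac14e_{j+1}-\tfrac1{16}\lambda_j\ \ge\ d(o_{b_j},o_{a_{j+2}}).
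\end{align*}

The state $(r,(n+1)\Delta)$ follows the last kept state, since all $T_i$ are at most $n\Delta$. We have obtained a route with at most $J$ blocks and reward at least $OPT/2$, which proves Lemma~\ref{lem:times}. \qed

\end{document}
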